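# Virasoro Localization and the Growth of Quantum Invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a negative central charge forces quantum invariants of 3-manifolds to grow exponentially with hyperbolic volume. For every strongly rational vertex algebra of central charge $c<0$, a positive proportion of suitably random mapping tori have Turaev–Viro invariant of absolute value at least $\exp\big((-c/6\pi-o(1))\operatorname{Vol}\big)$. No limit in $c$ is taken. For $\mathcal W$-algebras this gives lower bounds of volume conjecture type in every rank, and in particular for Galois conjugates of the $PSU(n)$ invariants. The proof compares the vacuum section of the sheaf of coinvariants with the renormalized volume. We also show that the heat operators on non-abelian theta functions have infinite monodromy over every non-isotrivial family of curves whenever they do over the whole moduli space.

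## 1. Introduction.

### 1.1. Heat operators and their monodromy.

Ben-Zvi and Frenkel [BF] derive the heat operators on non-abelian theta functions from the localization of Virasoro modules on the moduli stack $\mathfrak M_g$ of curves. The same procedure attaches a projectively flat bundle of coinvariants to any strongly rational vertex algebra $V$. Its monodromy is a projective representation $\rho_V$ of the mapping class group $\operatorname{Mod}_g$.

The central charge $c$ enters this construction as a twist by a power of the Hodge line bundle. The twist cancels in the adjoint representation $\operatorname{Ad}\rho_V$, whose character at $\phi$ is the Turaev–Viro invariant $TV_V(M_\phi)$ of the mapping torus of $\phi$. We show that $c$ nevertheless bounds the size of these invariants from below.

### 1.2. Central charge and volume.

By a *complete family* we mean a non-constant map $S\to\mathfrak M_g$ from a smooth connected projective curve. Brownian motion on $S$ determines a symmetric random walk $w_1,w_2,\dots$ on $\pi_1(S)$, the *harmonic walk* (Section 4.1). Through the monodromy of the family, the walk gives random mapping tori $M_{w_j}$. Almost surely these are hyperbolic for large $j$, and their volumes tend to infinity.

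The vacuum vector of $V$ defines a section of the bundle of coinvariants. Its zero locus is a proper closed subset $Z_V\subset\mathfrak M_g$. For $g\ge3$ there are complete families not contained in $Z_V$, and for $g\geq4$ they can be chosen with monodromy group all of $\operatorname{Mod}_g$.

**1.2.1. Theorem.** *Let $V$ be a strongly rational vertex algebra of central charge $c<0$, and let $S$ be a complete family not contained in $Z_V$. The following statements hold for almost every path of the harmonic walk.*

1. *We have*
$$\liminf_{j\to\infty}\frac{\log\|\operatorname{Ad}\rho_V(w_j)\|}{\operatorname{Vol}(M_{w_j})}\ \ge\ -\frac{c}{6\pi}.$$
2. *There is a set $J\subset\mathbb N$ of positive lower density such that*
$$\liminf_{j\to\infty,\ j\in J}\frac{\log|TV_V(M_{w_j})|}{\operatorname{Vol}(M_{w_j})}\ \ge\ -\frac{c}{6\pi}.$$

*In particular, for every $g\ge3$ and $\epsilon>0$ there are closed hyperbolic 3-manifolds $M$ of arbitrarily large volume, fibered with fiber of genus $g$, such that*
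$$|TV_V(M)|\ge \exp\big((-c/6\pi-\epsilon)\operatorname{Vol}(M)\big).$$

### 1.3. Applications.

The theorem applies to the minimal series $\mathcal W$-algebras of negative central charge for any simple Lie algebra. In type $A$ it can be restated in terms of familiar invariants. Let $TV_{n,k}$ be the Turaev–Viro invariant of $PSU(n)$ at level $k$. This algebraic number is the squared modulus of the Witten–Reshetikhin–Turaev invariant.

**1.3.1. Theorem.** *Let $n,k\ge2$ be coprime. There is an automorphism $\sigma$ of $\overline{\mathbb Q}$ such that Theorem 1.2.1(2) holds for $\sigma(TV_{n,k})$, over every complete family outside a proper closed subset of $\mathfrak M_g$, with the constant*
$$\frac{(n-1)(k-1)(nk+n+k)}{6\pi\,(n+k)}.$$

For $n=2$ and $p=k+2$, this constant is $p/2\pi+O(1)$, the rate predicted by the volume conjecture of Chen and Yang [CY]. For fixed $n$ and $p=k+n\to\infty$, it is asymptotic to
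$$\frac{p}{n\pi}\cdot\frac{n^3-n}{6}.$$
The second factor is the number by which volume is multiplied when the hyperbolic holonomy is composed with the irreducible representation $SL_2\to SL_n$.

For families that are not complete, or that lie in $Z_V$, we prove a qualitative statement.

**1.3.2. Theorem.** *Let $G$ be simple and simply connected, $k\ge1$ and $g\ge2$. Suppose that the heat operators on the level $k$ theta functions for $G$ have infinite projective monodromy over $\mathfrak M_g$. Then they have infinite projective monodromy over every non-isotrivial algebraic family of smooth curves of genus $g$.*

**1.3.3.** These results fall short of the volume conjecture, which concerns a fixed manifold as the level grows. Here the level is fixed and the manifold varies in a particular random model. We prove no matching upper bound for $TV_V$.

### 1.4. Earlier work.

The Chen–Yang conjecture has been verified for special classes of manifolds by asymptotic analysis of explicit $\mathfrak{sl}_2$ state sums. These include the figure-eight knot complement [DKY], fundamental shadow link complements [BDKY], and certain Dehn fillings of the latter [Sh, MWYY]. Our argument uses no formula for $6j$-symbols, which is why it works in any rank.

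The expression $\exp(-c\operatorname{Vol}/6\pi)$ is familiar as the semiclassical partition function of three-dimensional gravity (see [CEZ]). Theorem 1.2.1 turns it into an inequality at finite $c$.

The idea of bounding Lyapunov exponents below by degrees of holomorphic subbundles is due to Eskin, Kontsevich, Möller and Zorich [EKMZ], following Kontsevich [Ko]. Daniel and Deroin [DD] gave a version for Brownian motion. We apply this idea to the line spanned by the vacuum and interpret its degree as a volume. Viaggi [Vi] proved a law of large numbers for volumes of random mapping tori, for finitely supported walks. Deroin and Marché [DM] studied characteristic classes of non-unitary quantum representations.

Theorem 1.3.2 is a short consequence of two known theorems and may be familiar to experts. It is close in spirit to the work of Eyssidieux and Funar [EF].

**1.4.1. Outline of the paper.** Section 2 recalls localization and constructs the vacuum section. Section 3 relates the Hodge bundle to hyperbolic volume. Theorem 1.2.1 is proved in Section 4 and specialized to $\mathcal W$-algebras in Section 5. Section 6 treats arbitrary families.

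## 2. Localization.

In this section we describe the flat bundles and their distinguished sections. Throughout, $\Sigma$ is a closed oriented surface of genus $g\geq2$, $\mathcal T$ is its Teichmüller space, and $\lambda$ is the Hodge line bundle.

### 2.1. Twisted $\mathcal D$-modules.

For $c\in\mathbb R$, let $\mathcal D_c$ be the sheaf of differential operators on the formal power $\lambda^{c/2}$. By a *smooth $\mathcal D_c$-module* we mean a $\mathcal D_c$-module $\mathcal E$ on $\mathfrak M_g$ that is a vector bundle of finite rank.

Since $\mathcal T$ is Stein and contractible, $\lambda$ has a nowhere vanishing holomorphic section $e$ on $\mathcal T$. This section identifies $\mathcal D_c$ with ordinary differential operators, so $\mathcal E$ acquires a flat connection on $\mathcal T$. Let $E$ be its space of flat sections, and fix a Hermitian norm on $E$. A section of $\mathcal E$ then takes the form
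$$s=f\cdot e^{c/2},\qquad f:\mathcal T\to E\ \text{ holomorphic}.$$

A mapping class $\gamma$ multiplies $e$ by the exponential of a holomorphic function, which is defined modulo $2\pi i$. As $c$ is real, $\gamma$ acts on $E$ by an operator $\rho(\gamma)$ that is defined, and multiplicative in $\gamma$, up to scalars of modulus one. Thus $\|\rho(\gamma)\|$ is well defined and submultiplicative. The operators $\operatorname{Ad}\rho(\gamma)$ form a linear representation on $\operatorname{End}E$.

Give $\lambda$ a $\operatorname{Mod}_g$-invariant Hermitian metric. If $s$ is a global section on $\mathfrak M_g$, then $F=|e|^{c/2}f$ satisfies $F(\gamma Y)\in U(1)\,\rho(\gamma)F(Y)$. Hence
$$\|F(\gamma Y)\|\le\|\rho(\gamma)\|\,\|F(Y)\|. \tag{2.1.1}$$

### 2.2. Vertex algebras.

A vertex operator algebra is *strongly rational* if it is simple, self-dual, of CFT type, rational and $C_2$-cofinite. We use the following facts about such an algebra $V$, whose central charge $c$ is rational.

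* The coinvariants of $V$ form a vector bundle $\mathcal E_V$ on $\overline{\mathfrak M}_g$, which is a $\mathcal D_c$-module on $\mathfrak M_g$. They are computed by inserting $V$ at an auxiliary point and do not depend on that point [DGT1, DGT2].
* At a nodal curve the coinvariants are the direct sum, over simple modules $W$, of the coinvariants on the normalization with $W,W'$ inserted at the preimages of the node. The isomorphism inserts the identity of the lowest weight space of $W$ [DGT2].
* The coinvariants make the category of $V$-modules into a modular fusion category $\mathcal C_V$. The monodromy $\rho_V$ is the associated Reshetikhin–Turaev representation [DW].

Let $TV_V$ be the Turaev–Viro invariant of $\mathcal C_V$. It is the product of the Reshetikhin–Turaev invariants for the two orientations [Tu], so
$$TV_V(M_\phi)=\operatorname{Tr}\rho_V(\phi)\cdot\operatorname{Tr}\big(\rho_V(\phi)^{-1}\big)=\operatorname{Tr}\operatorname{Ad}\rho_V(\phi). \tag{2.2.1}$$

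**2.2.1. Lemma.** *The vacuum vector defines a global section $s_V$ of $\mathcal E_V$ that is not identically zero on $\mathfrak M_g$.*

**2.2.2. Proof.** The vacuum is fixed by all changes of coordinate. It therefore gives a section of the pullback of $\mathcal E_V$ to the universal stable curve. The fibers of this curve are proper, reduced and connected, so the section descends to $\overline{\mathfrak M}_g$.

Evaluate it at a rational curve with $g$ nodes, and project to the summand with $W=V$ at every node. The lowest weight space of $V$ is spanned by the vacuum. The projection is therefore the class of $|0\rangle^{\otimes(2g+1)}$ in the coinvariants on $\mathbb P^1$. By propagation of vacua, this class spans that one-dimensional space. Thus $s_V\neq0$. Since $\mathcal E_V$ is locally free, $s_V$ does not vanish identically on the dense open substack $\mathfrak M_g$. ∎

We let $Z_V\subset\mathfrak M_g$ be the zero locus of $s_V$.

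## 3. Volumes.

In this section we connect the curvature of $\lambda$ with volumes of mapping tori. The letter $C$ denotes constants depending only on $g$, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

### 3.1. Renormalized volume.

For $X,Y\in\mathcal T$, consider the quasi-Fuchsian manifold with conformal boundary $\overline X\sqcup Y$. Let $V_R(X,Y)$ be its renormalized volume and $V_C(X,Y)$ the volume of its convex core. We need three facts.

**(V1)** $|V_C-V_R|\le C$ [Sc].

**(V2)** $V_R$ is $C$-Lipschitz in each variable for the Weil–Petersson metric [Sc].

**(V3)** There is a smooth $\operatorname{Mod}_g$-invariant metric on $\lambda$ such that, for every $X$,
$$c_1(\lambda)=\frac1{3\pi}\,dd^c\,V_R(X,\cdot).$$

To fix the constant in (V3), write $\omega=\sum d\ell_i\wedge d\tau_i$ for the Weil–Petersson form. The Quillen metric has $c_1(\lambda)=\omega/24\pi^2$ [ZT], and $dd^cV_R(X,\cdot)=\omega/8\pi$ [TT, KS]; see also [GM]. From now on $\lambda$ carries this metric.

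**3.1.1. Proposition.** *Let $s$ be a section of a smooth $\mathcal D_c$-module, and let $F$ be as in Section 2.1. For every $X\in\mathcal T$, the function*
$$h(Y)=\log\|F(Y)\|^2+\frac{c}{6\pi}V_R(X,Y)$$
*is plurisubharmonic on $\mathcal T$.*

**3.1.2. Proof.** By (V3), the function $\log|e|^2+\frac1{3\pi}V_R(X,\cdot)$ is pluriharmonic. Multiplying it by $c/2$ and adding the plurisubharmonic function $\log\|f\|^2$ gives $h$. ∎

### 3.2. Mapping tori.

By a theorem of Bers, every $X\in\mathcal T$ has a pants decomposition of length at most $C$. We call such a decomposition *short*.

**3.2.1. Proposition.** *Let $P$ be a short pants decomposition of $X$. Let $\phi$ be a pseudo-Anosov class such that $P$ and $\phi P$ have no curve in common. Then*
$$\operatorname{Vol}(M_\phi)\le V_R(X,\phi X)+C.$$

**3.2.2. Proof.** We combine a gluing construction used by Agol [Ag] with the doubling construction of Bonahon and Otal [BO].

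Put $Q=\phi P$, and regard $\Sigma\times[0,1]$ as a pared manifold with annuli around $P\times0$ and $Q\times1$. A simple closed curve disjoint from both $P$ and $Q$ would belong to both, so this pared manifold is acylindrical. By Thurston's theorem it carries a finite volume hyperbolic structure $N$ with rank one cusps along $P\cup Q$. The boundary of $N$ consists of totally geodesic thrice-punctured spheres.

These spheres are rigid, so the gluing prescribed by $\phi$ can be made isometric. The result is the complete hyperbolic structure on $M_\phi\setminus P$. Dehn filling decreases volume, so
$$\operatorname{Vol}(M_\phi)\le\operatorname{Vol}(N). \tag{3.2.1}$$

The double of $N$ is the complement of the link $P\cup Q$ in $\Sigma\times S^1$. Fill this link back in with cone angle $2\pi/m$. By Thurston's Dehn filling theorem, the resulting orbifold is hyperbolic for large $m$. As $m\to\infty$, its volume tends to $2\operatorname{Vol}(N)$ and the length of its singular locus tends to zero.

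By rigidity, the reflection of the double is realized by an isometry of the orbifold. One half is a compact hyperbolic manifold $N_m\cong\Sigma\times[0,1]$. Its boundary consists of totally geodesic pairs of pants meeting at interior angles $\pi/m$. Being locally convex, $N_m$ embeds as a convex subset of a quasi-Fuchsian manifold, with conformal boundary $(X',Y')$ say, and contains its convex core. The edges of $N_m$ are closed geodesics, and each face is the convex hull of its edges. So $N_m$ equals the convex core.

Take $m$ so large that $\operatorname{Vol}(N_m)\ge\operatorname{Vol}(N)-1$ and the edges have total length at most $1$. By Sullivan's theorem [EM], the conformal boundary is uniformly bi-Lipschitz to the boundary of the convex core. Thus $P$ has length at most $C$ on $X'$, and $Q$ has length at most $C$ on $Y'$.

A surface on which $P$ has total length $\ell$ lies within Weil–Petersson distance $\sqrt{2\pi\ell}$ of the unique point of the completion of $\mathcal T$ at which $P$ is pinched [Wo]. It follows that $d_{WP}(X,X')\le C$, and likewise $d_{WP}(\phi X,Y')\le C$. Now (V1) and (V2) give
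$$\operatorname{Vol}(N)-1\le V_C(X',Y')\le V_R(X,\phi X)+C.$$
Together with (3.2.1), this proves the proposition. ∎

## 4. Complete Families.

In this section we average Proposition 3.1.1 over Brownian paths and then pass from norms to traces.

### 4.1. The harmonic walk.

Let $g\ge3$. The Satake compactification of the moduli space of curves with level $3$ structure has boundary of codimension two. A general complete intersection curve in it is therefore a complete family, and it is not contained in any prescribed proper closed subset. For $g\ge4$, curves with automorphisms also occur in codimension at least two, so the level structure can be dropped. The Lefschetz theorem then shows that $\pi_1(S)\to\operatorname{Mod}_g$ is onto.

Now let $S$ be any complete family. Write $S=\mathbb D/\Gamma$, where $\mathbb D$ is the hyperbolic disc, and let $X(\cdot):\mathbb D\to\mathcal T$ be the equivariant holomorphic lift. Fix $o\in\mathbb D$, put $X=X(o)$, and let $B_t$ be Brownian motion started at $o$.

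We use the discretization of Furstenberg and Lyons–Sullivan in the following form [LS, BL, KL]. There is a symmetric probability measure $\mu$ on $\Gamma$, with full support and finite first moment. Its random walk $w_j$ can be coupled with $B_t$ and with random times $T_j$ so that, almost surely,
$$d(B_{T_j},w_jo)\ \text{ is bounded},\qquad T_j/j\to T, \tag{4.1.1}$$
where $0<T<\infty$ is a constant. This is the harmonic walk.

The image of $\Gamma$ in $\operatorname{Mod}_g$ is infinite and irreducible [Shi]. It is not virtually cyclic, since its action on $H^1(\Sigma)$ has infinite image with semisimple Zariski closure, by the theorems of Torelli and Deligne. So it is non-elementary.

By [BCK], the translation length of $w_j$ on the curve complex tends to infinity almost surely. Thus $w_j$ is pseudo-Anosov for large $j$, and a fixed pants decomposition $P$ eventually shares no curve with $w_jP$. Moreover $\operatorname{Vol}(M_{w_j})\to\infty$, since this volume is comparable to the translation length on the pants graph [Br].

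**4.1.1. Lemma.** *There is a constant $v>0$ such that $V_R(X,X(B_t))/t\to v$ almost surely and in mean. Almost surely,*
$$\limsup_{j\to\infty}\frac{\operatorname{Vol}(M_{w_j})}{j}\le vT.$$

**4.1.2. Proof.** Put $R(z)=V_R(X,X(z))$. By (V2) and the compactness of $S$, the gradient of $R$ is bounded. By (V3), $\Delta R$ descends to a smooth non-negative function on $S$. This function is not zero, because the family is non-constant.

In Itô's formula
$$R(B_t)=R(o)+m_t+\tfrac12\int_0^t\Delta R(B_s)\,ds,$$
the martingale $m_t$ has quadratic variation $O(t)$. Hence $m_t/t\to0$ almost surely and in mean. The ergodic theorem on $S$ gives the first claim, with $v$ equal to half the mean value of $\Delta R$.

By (4.1.1) and the gradient bound, $V_R(X,w_jX)/j\to vT$. The second claim now follows from Proposition 3.2.1. ∎

### 4.2. Growth of the monodromy.

**4.2.1. Theorem.** *Let $\mathcal E$ be a smooth $\mathcal D_c$-module with a global section that does not vanish identically on $S$. Then, almost surely,*
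$$\Lambda:=\lim_{j\to\infty}\frac1j\log\|\operatorname{Ad}\rho(w_j)\|\ \ge\ -\frac{c}{6\pi}\,vT.$$

**4.2.2. Proof.** Choose a relatively compact fundamental domain $\Omega\subset\mathbb D$, and define $\gamma_t\in\Gamma$ by $B_t\in\gamma_t\Omega$. Since $\Gamma$ is cocompact, $\big|\log\|\rho(\gamma_t)\|\big|$ is at most a constant times $1+d(o,B_t)$. By the subadditive ergodic theorem, there is a constant $a$ such that
$$\frac1t\log\|\rho(\gamma_t)\|\to a$$
almost surely and in mean.

The function $\|F(X(z))\|$ is bounded on $\Omega$. So (2.1.1) gives a constant $K$ such that
$$h(X(B_t))\le 2\log\|\rho(\gamma_t)\|+\frac{c}{6\pi}R(B_t)+K. \tag{4.2.1}$$

By Proposition 3.1.1, $h\circ X$ is subharmonic on $\mathbb D$, and by hypothesis it is not identically $-\infty$. Its averages over circles about $o$ are thus finite and increase with the radius. The law of $B_t$ is invariant under rotations about $o$, and its density is uniformly bounded for $t\ge1$. Since $h\circ X$ is locally integrable, the expectation of $h(X(B_t))$ is bounded below for $t\ge1$.

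Take expectations in (4.2.1), divide by $t$, and apply Lemma 4.1.1. We obtain
$$2a\ge-\frac{c}{6\pi}v.$$

By (4.1.1), $\frac1j\log\|\rho(w_j)\|\to aT$. The sequence $\frac1j\log\|\rho(w_j)^{-1}\|$ also converges almost surely, by the subadditive ergodic theorem. Its limit is again $aT$, because $w_j^{-1}$ and $w_j$ have the same law. For the Hilbert–Schmidt norm on $\operatorname{End}E$ we have $\|\operatorname{Ad}A\|=\|A\|\,\|A^{-1}\|$. Hence $\Lambda=2aT$, and the theorem follows. ∎

**4.2.3. Remark.** The constant in Theorem 4.2.1 cannot be improved. The inclusion of $\lambda$ in the flat bundle $\bigwedge^gH^1$ is a nowhere vanishing section of a smooth $\mathcal D_{-2}$-module. Kontsevich's formula for the sum of the Lyapunov exponents of $H^1$ [Ko] says that equality holds in this case.

### 4.3. Traces.

**4.3.1. Lemma.** *Let $\tau$ be a finite-dimensional complex representation of $\Gamma$, with top Lyapunov exponent $\Lambda$ for the walk $w_j$. Almost surely, there is a set $J$ of positive lower density along which*
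$$\frac1j\log|\operatorname{Tr}\tau(w_j)|\to\Lambda.$$

**4.3.2. Proof.** Passing to the semisimplification changes neither the character nor the top exponent [FK], so we may assume that $\tau$ is semisimple. The span $\mathcal A$ of $\tau(\Gamma)$ is then a semisimple algebra, and the form $\operatorname{Tr}(xy)$ is non-degenerate on $\mathcal A$.

Choose $f_1,\dots,f_r\in\Gamma$ whose images span $\mathcal A$. There is $\delta>0$ such that
$$\max_i|\operatorname{Tr}(x\,\tau(f_i))|\ge\delta\|x\|\qquad\text{for all }x\in\mathcal A.$$
Put $\eta=\min_i\mu(f_i)>0$. Conditionally on $w_1,\dots,w_{j-1}$, the event
$$|\operatorname{Tr}\tau(w_j)|\ge\delta\,\|\tau(w_{j-1})\|$$
has probability at least $\eta$. Let $J$ be the set of $j$ for which it occurs. By the strong law for bounded martingale differences, $J$ almost surely has lower density at least $\eta$.

This gives the lower bound for the limit along $J$. The upper bound follows from $|\operatorname{Tr}x|\le(\dim\tau)\|x\|$. ∎

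**4.3.3. Proof of Theorem 1.2.1.** Apply Theorem 4.2.1 to $\mathcal E_V$ and $s_V$. It gives $\Lambda\ge(-c/6\pi)\,vT>0$. Dividing by the volume bound of Lemma 4.1.1 proves (1).

For (2), apply Lemma 4.3.1 to $\tau=\operatorname{Ad}\rho_V$, use (2.2.1), and divide by the same bound. The last assertion follows from Lemma 2.2.1 and the construction of complete families in Section 4.1. ∎

## 5. $\mathcal W$-Algebras.

In this section we apply Theorem 1.2.1 to Drinfeld–Sokolov reductions of affine Kac–Moody algebras.

### 5.1. The minimal series.

Let $\mathfrak g$ be a simple Lie algebra of rank $\ell$, with Coxeter number $h$, dual Coxeter number $h^\vee$ and lacing number $r^\vee$. Let $p\ge h^\vee$ and $q\ge h$ satisfy $\gcd(q,pr^\vee)=1$. By Arakawa's theorems [Ar1, Ar2], the simple principal $\mathcal W$-algebra $\mathcal W_{\mathfrak g}(p,q)$ of level $-h^\vee+p/q$ is strongly rational. Its central charge is [FKW]
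$$c=\ell-\frac{12\,|p\varrho^\vee-q\varrho|^2}{pq},$$
where $\varrho$ and $\varrho^\vee$ are the half-sums of the positive roots and coroots.

For fixed $q$ this is negative once $p$ is large. Theorem 1.2.1 then applies, with
$$-\frac{c}{6\pi}=\frac{p}{q\pi}\cdot2|\varrho^\vee|^2+O(1).$$
Here $2|\varrho^\vee|^2$ is the Dynkin index of the principal $\mathfrak{sl}_2\subset\mathfrak g$. There are countably many of these algebras, so a single very general complete family serves for all of them.

### 5.2. Type $A$.

**5.2.1. Proof of Theorem 1.3.1.** Take $\mathfrak g=\mathfrak{sl}_n$, $p=n+k$, $q=n$, and $V=\mathcal W_{\mathfrak g}(p,q)$. Since $12|\varrho|^2=n(n^2-1)$,
$$c=n-1-\frac{(n^2-1)k^2}{n+k}=-\frac{(n-1)(k-1)(nk+n+k)}{n+k}<0.$$
It remains to show that $TV_V$ is a Galois conjugate of $TV_{n,k}$.

Let $K$ be the fusion ring of $SU(n)$ at level $k$. It is graded by $\mathbb Z/n$, and its degree zero part $K_0$ is the fusion ring of $PSU(n)$. The generating simple current has degree $k$, which is prime to $n$. Hence
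$$K\cong K_0\otimes\mathbb Z[\mathbb Z/n]$$
as based rings, and $K_0$ has no non-trivial invertible basis element.

Since $\gcd(p,n)=1$, the fusion ring of $V$ is the tensor product of the degree zero part at level $p-n$ with the full fusion ring at level $q-n$ [FKW, AE]. The second level is zero, so the fusion ring of $V$ is $K_0$. Thus $\mathcal C_V\boxtimes\operatorname{Vec}_{\mathbb Z/n}$ has fusion ring $K$.

Kazhdan and Wenzl [KW] classified the fusion categories with this ring. Each is obtained from the semisimplified quantum $\mathfrak{sl}_n$ category, with Hecke parameter a primitive $p$th root of unity, by twisting the associator with a 3-cocycle of the grading group. The twist does not affect the degree zero part, and all primitive $p$th roots of unity are Galois conjugate. So $\mathcal C_V$ is equivalent, as a fusion category, to a Galois conjugate of the category of $PSU(n)$ at level $k$.

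A modular category with no non-trivial invertible objects has no non-trivial grading, and therefore has only one spherical structure. The equivalence is thus spherical. The Turaev–Viro state sum depends only on the spherical fusion category, and it commutes with Galois conjugation. Hence $TV_V=\sigma(TV_{n,k})$ for some $\sigma$, and Theorem 1.2.1 applies. ∎

**5.2.2. Remark.** For coprime $n$ and $k$, the monodromy of the heat operators of [BF] for $SL_n$ is the tensor product of the $PSU(n)$ representation with a representation of finite projective image [La, AU]. So the bound of Theorem 1.2.1(1), with the constant of Theorem 1.3.1, holds for a Galois conjugate of that monodromy.

## 6. Arbitrary Families.

In this section we drop all hypotheses on the family other than non-isotriviality.

### 6.1. Contractions of the moduli space.

We use two known results.

**(S)** Let $\mathbb L$ be a semisimple complex local system on a normal projective variety $Y$. There is a morphism $Y\to Z$ with connected fibers onto a normal projective variety, which contracts an irreducible curve exactly when $\mathbb L$ has finite monodromy on its normalization [Ey, DY].

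**(N)** For $g\ge2$, a non-constant morphism from the coarse space $\overline M_g$ to a projective variety contracts no curve that meets $M_g$ [GKM, (0.9)–(0.11)].

**6.1.1. Proposition.** *Let $\tau$ be a semisimple complex representation of $\operatorname{Mod}_g$ with infinite image, in which all Dehn twists have finite order. Then $\tau$ has infinite image on the monodromy group of every non-isotrivial algebraic family of smooth curves.*

**6.1.2. Proof.** By Selberg's lemma, there is a normal subgroup $\Gamma'\subset\operatorname{Mod}_g$ of finite index, contained in the level $3$ subgroup, such that $\tau(\Gamma')$ is torsion-free. Let $Y$ be the normalization of $\overline M_g$ in $\mathcal T/\Gamma'$.

The local monodromy group at a boundary point of $Y$ consists of products of commuting Dehn twists. Their images have finite order and lie in $\tau(\Gamma')$, so they are trivial. Hence $\tau|_{\Gamma'}$ extends to a semisimple local system $\mathbb L$ on $Y$.

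Let $Y\to Z$ be the morphism given by (S). It is non-constant, since $\mathbb L$ has infinite monodromy on a general complete intersection curve. The finite group $H=\operatorname{Mod}_g/\Gamma'$ preserves the isomorphism class of $\mathbb L$, so it acts on $Z$. We obtain a non-constant morphism $\overline M_g=Y/H\to Z/H$.

Suppose that $\tau$ has finite image over some non-isotrivial family. Restrict the family to a curve on which it is still non-isotrivial, and pass to a finite cover that maps to $Y$. By (S), the closure of the image is contracted in $Z$. Its image in $\overline M_g$ is then a curve that meets $M_g$ and is contracted in $Z/H$. This contradicts (N). ∎

**6.1.3. Proof of Theorem 1.3.2.** The bundle of theta functions with its heat operators is dual to $\mathcal E_V$ for the integrable vertex algebra $V=L_k(\mathfrak g)$ [La, BF]. Dehn twists act semisimply under $\operatorname{Ad}\rho_V$. Their eigenvalues are $e^{2\pi i(a-b)}$ for conformal weights $a,b\in\mathbb Q$, so they have finite order. The representation $\operatorname{Ad}\rho_V$ is semisimple, as it is for every modular category [Go]. Apply Proposition 6.1.1. ∎
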